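\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\gog}{\mathfrak g}
\newcommand{\goh}{\mathfrak h}
\newcommand{\gou}{\mathfrak u}
\newcommand{\gov}{\mathfrak v}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfn}{\mathbf n}
\newcommand{\bfp}{\mathbf p}
\newcommand{\bfq}{\mathbf q}
\newcommand{\rmm}{\mathrm m}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
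\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Structure of multi-invariant measures]{The structure of multi-invariant measures on nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the ergodic invariant measures of an arbitrary $\bZ^r$-action by nilmanifold automorphisms, up to zero entropy and rank one behavior. Every such measure is an average of Haar measures on compact orbits, and the entropy that these orbits do not explain comes from subquotients of rank one. If no subquotient has rank zero, the remaining entropy is carried by compact fibers, which are orbits of a product of rank one groups, over a base of zero entropy. An example shows that this last hypothesis cannot be dropped.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Main results}

Let $X=G/\Gamma$ be a compact nilmanifold, with $G$ connected, simply connected and nilpotent, and let $\alpha:\bfn\mapsto\alpha^\bfn$ be an action of $\bZ^r$ on $X$ by automorphisms. The {\bf rank} of an action is the torsion-free rank of its image. Actions of rank at most one are called {\bf virtually cyclic}. Throughout, $\mu$ is an ergodic $\alpha$-invariant probability measure on $X$.

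A {\bf tower} consists of a finite index subgroup $\Sigma\subset\bZ^r$ and $\alpha|_\Sigma$-invariant rational subgroups $G=G_0\supsetneq\dots\supsetneq G_J=\{e\}$, with $[G,G_{j-1}]\subset G_j$, such that $\Sigma$ acts totally irreducibly on each torus
$$Z_j=G_{j-1}/G_j(\Gamma\cap G_{j-1}).$$
Towers always exist. The factor $X_j=G/G_j\Gamma$ is a principal $Z_j$-bundle over $X_{j-1}$, and we call the $Z_j$ the {\bf layers}. Their ranks do not depend on the tower, up to order. A subgroup $H$ {\bf covers} $Z_j$ if $(H\cap G_{j-1})G_j=G_{j-1}$.

A {\bf rational family} $H$ is a measurable choice of connected subgroups $H_x\subset G$ such that, for $\mu$-a.e. $x$, the orbit $H_x.x$ is compact and $H_{\alpha^\bfn x}=\alpha^\bfn H_x$ for all $\bfn$. Its {\bf base} is the factor of $(X,\mu,\alpha)$ generated by $x\mapsto H_x.x$. It is a {\bf Haar family} if the conditional measures of $\mu$ over the base are the Haar measures $\rmm_{H_x.x}$ on these orbits. The subgroups in a rational family always lie in one orbit of a compact abelian group of automorphisms of $G$ (Lemma \ref{Recurrence}).

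Our first result has no hypothesis on the action or on the measure.

\begin{theorem}\label{Main}
There is a Haar family $L$ with the following property. For every tower, every $\alpha|_\Sigma$-ergodic component $\mu'$ of $\mu$, and every layer $Z_j$ of rank at least $2$,
\begin{enumerate}
\item either $L_x$ covers $Z_j$ for $\mu'$-a.e. $x$;
\item or, under $\mu'$, the extension $X_j\to X_{j-1}$ has zero relative entropy for every $\alpha^\bfn$, $\bfn\in\Sigma$.
\end{enumerate}
The entropy of $\alpha^\bfn$ on the base of $L$ has the form $\sum_ic_i|\chi_i(\bfn)|$, where $c_i\geq0$ and the $\chi_i$ are Lyapunov exponents of layers of rank one.

In particular, if no layer has rank one, then $\mu$ is an extension of a zero entropy action by Haar measures on compact orbits.
\end{theorem}

Next we show that the rank one entropy is also carried by algebraic fibers.

\begin{theorem}\label{Three}
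Suppose that no layer has rank zero. Then there are a Haar family $L$ and rational families $M^1,\dots,M^k,M$, with $L_x\subset M^i_x\subset M_x$, such that:
\begin{enumerate}
\item $L_x$ and the $M_x^i$ are normal in $M_x$, and $M_x/L_x$ is the direct product of the groups $M_x^i/L_x$;
\item For each $i$, the Lyapunov exponents of $M_x^i/L_x$ are proportional to one another;
\item The base of $M$ has zero entropy for every $\alpha^\bfn$.
\end{enumerate}
\end{theorem}

For Anosov actions the groups can be taken constant, and the rank one pieces virtually cyclic.

\begin{theorem}\label{Anosov}
Suppose that some $\alpha^\bfn$ is hyperbolic. Then there is a finite index subgroup $\Sigma\subset\bZ^r$ such that, for each $\alpha|_\Sigma$-ergodic component $\mu'$ of $\mu$, there are $\alpha|_\Sigma$-invariant connected subgroups $L\lhd M\subset G$, with compact orbits $\mu'$-a.e., satisfying:
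\begin{enumerate}
\item $\mu'$ is invariant under left translations by $L$;
\item $M/L$ is a direct product of invariant subgroups, on each of which $\alpha|_\Sigma$ is virtually cyclic;
\item The factor $x\mapsto M.x$ has zero entropy for every $\alpha^\bfn$, $\bfn\in\Sigma$.
\end{enumerate}
\end{theorem}

By Theorem \ref{Main}, the conclusion of Theorem \ref{Three} also holds, with $M=L$, when no layer has rank one. It is natural to expect it for all actions. This is false.

\begin{theorem}\label{Example}
There are a $\bZ^2$-action by automorphisms of a nilmanifold, with a layer $Z$ of rank $2$, and an ergodic invariant measure, such that no Haar family covers $Z$, while every rational family whose base has zero entropy covers $Z$. The conclusion of Theorem \ref{Three} fails for this measure.
\end{theorem}

Theorem \ref{Main} also yields rigidity of measurable maps.

\begin{corollary}\label{Maps}
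Suppose $\alpha$ has no virtually cyclic algebraic factor, and let $\alpha'$ be any $\bZ^r$-action by automorphisms of a nilmanifold $X'$. Every measurable equivariant map from $(X,\rmm_X)$ to $X'$ agrees almost everywhere with an affine map.
\end{corollary}

We do not classify the zero entropy base. Even for irreducible actions on tori, that is an open problem of the same kind as Furstenberg's conjecture. Also, without hyperbolicity we prove only that the exponents of each $M^i_x/L_x$ are proportional, and not that the action on it is virtually cyclic.

\subsection{Background}

The subject goes back to Furstenberg's work \cite{F67} on $\times2$ and $\times3$, and to Rudolph's theorem \cite{R90} that Lebesgue measure is the only ergodic measure of positive entropy for that action. Katok and Spatzier \cite{KS96} treated toral automorphisms under additional assumptions. The general toral case was announced by Einsiedler and Lindenstrauss in \cite{EL03} and proved in \cite{EL22}.

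\begin{theorem}[{\cite[Theorem 1.3]{EL22}}]\label{EL}
Let $\bZ^r$, $r\geq2$, act by automorphisms on a torus $T$, without virtually cyclic factors, and let $\nu$ be an ergodic invariant probability measure. There is a finite index subgroup $\Sigma$ such that each $\Sigma$-ergodic component of $\nu$ is invariant under translations by a $\Sigma$-invariant closed subgroup $T'$, and has zero entropy on $T/T'$ for all elements of $\Sigma$.
\end{theorem}

On nilmanifolds, Kalinin and Spatzier \cite{KS05} obtained such a description for diagonalizable actions. They require either total non-symplecticity or an ergodicity condition on singular directions, together with either real eigenvalues or weak mixing. They also proved Corollary \ref{Maps} for isomorphisms between diagonalizable actions. For general actions, the strongest result we know is due to Wang.

\begin{theorem}[{\cite[Theorem 1.1]{W18}}]\label{Wang}
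If $\mu\neq\rmm_X$, then after restriction to a finite index subgroup, each ergodic component of $\mu$ has a non-trivial algebraic factor that is virtually cyclic or has zero entropy for all elements.
\end{theorem}

This characterizes $\rmm_X$, but it says nothing more about $\mu$ once either kind of factor is present. As noted in \cite{EL22}, it does not contain Theorem \ref{EL}. Wang also gave a Heisenberg example for which Theorem \ref{EL} has no analogue with one fixed subgroup. That measure is an average, over a circle, of translates of a compact orbit, and it is the reason why $L_x$ must be allowed to vary. Theorem \ref{Main} implies Theorem \ref{Wang} (see \S\ref{SecCons}) and applies equally in the presence of both obstructions.

We follow \cite{EL03,EL22,W18} in obtaining invariance by conditioning on a factor whose entropy vanishes along a hyperplane, and \cite{KS05,W18} in passing from invariance to compact orbits and their normalizers. Two further ingredients are needed.

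The first is the product structure of leafwise measures, due to Einsiedler and Katok \cite{EK03} in the diagonalizable case. The version in \cite{W18} assumes that the leafwise measures have isometric support. We remove this assumption by an information estimate, in the spirit of the invariance principle \cite{L86,CP22}. The resulting additivity of entropy is already known for smooth actions \cite{BRW23}.

The second is a rationality property of leafwise measures, Proposition \ref{Rational}. Arithmetic of this kind appears for irreducible toral actions in \cite{EL03}. Our comparison of rational approximations at consecutive scales resembles the argument of Solomyak and Shmerkin used in \cite{H14}.

\subsection{Organization of paper}

Section \ref{SecPrelim} collects standard facts. Sections \ref{SecProd} and \ref{SecLayers} treat the product structure and the entropy of a layer, and Section \ref{SecHaar} deduces Theorem \ref{Main}. The rationality property is proved in Section \ref{SecRat}, and Theorems \ref{Three} and \ref{Anosov} in Section \ref{SecRankOne}. Section \ref{SecExample} constructs the example.

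\section{Preliminaries}\label{SecPrelim}

\subsection{Layers and Lyapunov exponents}

For the facts in this paragraph and the next, see \cite[\S\S2.1--2.3]{W18}. The Lie algebra splits as $\gog=\bigoplus\gov^\chi$, where the Lyapunov exponents $\chi$ are linear functionals on $\bR^r$ and $[\gov^\chi,\gov^{\chi'}]\subset\gov^{\chi+\chi'}$. For $\chi\neq0$, the coarse Lyapunov subgroup $V^{[\chi]}$ has Lie algebra $\bigoplus_{c>0}\gov^{c\chi}$. The unstable subgroup $G^u_\bfn$ has Lie algebra $\bigoplus_{\chi(\bfn)>0}\gov^\chi$, and it acts freely on $X$. We call $\bfn$ {\bf regular} if no non-zero exponent vanishes at $\bfn$.

The rational Lie algebra of a layer is a number field on which $\Sigma$ acts by units. The eigenvalue functionals correspond to the embeddings of this field, and remain distinct on every finite index subgroup. The exponents of a layer sum to zero. They all vanish exactly when its rank is zero, and are all proportional exactly when its rank is at most one.

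Let $\Gamma_x$ be the stabilizer of $x\in X$. A connected subgroup $H$ is {\bf rational at $x$} if it is rational with respect to $\Gamma_x$, or equivalently if $H.x$ is compact. This property passes to intersections, normalizers, commutator subgroups and generated subgroups.

\subsection{Leafwise measures and entropies}

For invariant $\sigma$-algebras $\cA$ and $\cB$, let $h(\bfn,\cB|\cA)$ be the entropy of $\alpha^\bfn$ on $\cB$ relative to $\cA$. We omit $\cB$ if it is the Borel $\sigma$-algebra, and $\cA$ if it is trivial. These entropies are finite, and we use the Abramov--Rokhlin formula freely.

Realize $\cA$ as a factor $Y$, and view $\mu$ as a measure on $X\times Y$, with $G$ acting on the first coordinate. An $\alpha$-invariant connected subgroup $V\subset G^u_\bfn$ then has leafwise measures $\mu_x^{V|\cA}$. These are Radon measures on $V$, defined up to scalars, which describe the conditional measures of $\mu$ on bounded pieces of $V$-orbits in $X\times Y$. Equalities between them are understood up to scalars. We need the following facts from \cite[\S\S6--7]{EL10} and \cite[\S\S2.4--2.5]{W18}.

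\begin{enumerate}
\item[(L1)] The measures $\mu_x^{V|\cA}$ are $\alpha$-equivariant and have $e$ in their support. On a conull set, if $x$ and $v.x$ lie in the same atom of $\cA$, then $\mu_x^{V|\cA}$ is the right translate of $\mu_{v.x}^{V|\cA}$ by $v$.
\item[(L2)] For a ball $B\subset V$ around $e$, the limit
$$h(\bfn,V|\cA)=\lim_{k\to\infty}-\tfrac1k\log\mu_x^{V|\cA}(\alpha^{-k\bfn}B)$$
exists and is constant a.e. It is at most $\log|\det\alpha^\bfn|_\gov|$, and it equals $h(\bfn|\cA)$ if $V=G^u_\bfn$.
\item[(L3)] If $\mu_x^{V|\cA}$ is a.e. the Haar measure of a connected subgroup $I_x$ that depends $\cA$-measurably on $x$, then the conditional measure $\mu_x^\cA$ is $I_x$-invariant.
\item[(L4)] Let $a=\alpha^\bfn$. There are finite partitions $\cP$ of $X$, of arbitrarily small diameter, with the following property. Let $\xi(x)$ consist of the points in the $\cA$-atom and the local $G_\bfn^u$-leaf of $x$ that have the same $\cP$-name as $x$ at all times $k\leq0$. Then $\xi$ is subordinate to $G_\bfn^u$ in $X\times Y$, and the atoms of $a^k\xi$ exhaust the leaves. Writing $\cP_I=\bigvee_{k\in I}a^{-k}\cP$ and $\xi_k=a^{-k}\xi=\xi\vee\cP_{(0,k]}$, one has $-\frac1k\log\mu_x^\xi(\xi_k(x))\to h(\bfn|\cA)$ a.e.
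\end{enumerate}

A measurable function $f$ is {\bf constant along $V$} if $f(x)=f(v.x)$ whenever $v\in V$ and both points lie in a certain conull set. We apply the term to sets through their indicators, and to $\sigma$-algebras through their sets. If $\cB$ is constant along $V$, it is contained, modulo null sets, in every $V$-subordinate $\sigma$-algebra. Hence
\begin{equation}\label{Same}
\mu_x^{V|\cA\vee\cB}=\mu_x^{V|\cA}\quad\text{a.e.}
\end{equation}

\subsection{Equivariant families}

\begin{lemma}\label{Recurrence}
Let $\bZ^r$ act linearly on a finite-dimensional real vector space, and let $K$ be the compact abelian group generated by the elliptic Jordan parts. Let $x\mapsto E_x$ be a measurable equivariant family of subspaces. Then a.e. $E_x$ is invariant under the hyperbolic and unipotent Jordan parts. In particular it is {\bf graded}, that is, the sum of its intersections with the Lyapunov subspaces. The law of $E_x$ is the invariant measure on a $K$-orbit, and $E_x$ is constant along every $G^u_\bfn$.
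\end{lemma}

\begin{proof}
A recurrent point of a projective transformation is fixed by its hyperbolic and unipotent parts. Apply this in an exterior power, using Poincar\'e recurrence. Thus $\bZ^r$ moves $E_x$ through $K$, and ergodicity gives the law.

Take a $K$-invariant metric on the Grassmannian. The distance between $E_x$ and $E_y$ does not change when the action is applied to both points. Two points of a suitable conull set visit some Luzin set with frequencies greater than $\frac12$ under $\alpha^{-\bfn}$, hence simultaneously infinitely often. If $y\in G_\bfn^u.x$, their orbits are asymptotic, so $E_x=E_y$.
\end{proof}

The last argument also shows that the finite partition into $\alpha|_\Sigma$-ergodic components is constant along every $G_\bfn^u$. All our constructions from leafwise measures therefore commute with restriction to such a component. {\bf Whenever layers are involved, we may and do assume that $\Sigma=\bZ^r$.}

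\begin{lemma}\label{Family}
Let $H$ be a rational family. The following hold on a conull set.
\begin{enumerate}
\item As $x=g\Gamma$ varies with $g$ in a bounded set, $g^{-1}H_xg$ takes finitely many values. Consequently a point of $H_x.x$ close to $x$ has the form $w.x$ with $w\in H_x$ close to $e$, uniformly in $x$.
\item If $x$ and $v.x$ belong to the conull set, with $v\in G^u_\bfn$, then $v$ normalizes $H_x$. If moreover $v.x\in H_x.x$, then $v\in H_x$.
\item For each $j$, either $H_x$ always covers $Z_j$, or always $H_x\cap G_{j-1}\subset G_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\gog_\bZ$ be the lattice spanned by $\log\Gamma$, and use a $K$-invariant inner product. Define the height of $H_x$ as the covolume of $\goh_x\cap\Ad_g\gog_\bZ$ in $\goh_x$. By Lemma \ref{Recurrence}, $\alpha^\bfn$ multiplies the height by a constant. This constant is $1$ by recurrence, so the height is constant by ergodicity. There are only finitely many rational subspaces of bounded height.

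(2) We have $H_{v.x}=H_x$ by Lemma \ref{Recurrence}. After applying a power of $\alpha^{-\bfn}$, we may take $v$ arbitrarily close to $e$. Then $g^{-1}H_xg$ and $(vg)^{-1}H_x(vg)$ are arbitrarily close members of a finite set, so they coincide. The second claim follows from (1) in the same way.

(3) Since $G_{j-1}/G_j$ is central in $G/G_j$, its rational structure does not depend on $x$. The image of $\goh_x\cap\gog_{j-1}$ in $\gog_{j-1}/\gog_j$ is rational and equivariant. It has countably many possible values, hence finitely many by ergodicity. Total irreducibility finishes the proof.
\end{proof}

\begin{lemma}\label{Closure}
Let $H_x$ be an equivariant family of connected subgroups, measurable with respect to an invariant $\sigma$-algebra $\cA$, such that $\mu_x^\cA$ is $H_x$-invariant. Let $L_x$ be the smallest subgroup rational at $x$ that contains $H_x$. Then $L$ is a Haar family, and $\mu_x^\cA=\int\rmm_{L_y.y}\,d\mu_x^\cA(y)$.
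\end{lemma}

\begin{proof}
By the nilpotent case of Ratner's theorems \cite{R91}, the orbit closures of a connected subgroup partition $X$. Each is the orbit of the smallest subgroup that contains the given one and is rational there, and each carries a unique invariant probability measure. Apply this to $\mu_x^\cA$.
\end{proof}

\section{The product structure}\label{SecProd}

Along a direction in $\ker\chi$, the action distorts $V^{[\chi]}$ only polynomially. Locating a point in that direction up to time $N^2$ thus costs $O(\log N)$ bits, too few to be correlated with $N$ different scales in an expanding direction. This replaces the usual isometry argument.

\begin{proposition}\label{Product}
Let $V=V^{[\chi]}$ and $\bfp\in\ker\chi$. Let $U$ be an $\alpha$-invariant connected subgroup, normalized by $V$, whose exponents are positive at $\bfp$. Put $W=VU$. For any invariant $\cA$ there is a conull set on which:
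\begin{enumerate}
\item $\mu_x^{W|\cA}$ is the image of $\mu_x^{V|\cA}\times\mu_x^{U|\cA}$ under $(v,u)\mapsto vu$;
\item $\mu_{u.x}^{V|\cA}=\mu_x^{V|\cA}$ whenever $u\in U$ and $x,u.x$ lie in the same atom of $\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on $X\times Y$. Note that $W$ lies in an unstable subgroup, so it acts freely.

{\it Step 1: Boxes.} A box is a set
$$D=\{vu.b:\ v\in B_V,\ u\in B_U,\ b\in S\times Y\},$$
where $B_V,B_U$ are open balls around $e$, $S$ is a compact disc transverse to the $W$-orbits, and the parametrization is injective up to the boundary. Fixing $b$ gives a plaque. There are countably many boxes such that every compact piece of an orbit lies in one of their plaques. By varying the radii, we may assume that the boundaries of the plaques form a null set.

It suffices to prove that $v$ and $u$ are independent for the conditional measure on almost every plaque. Indeed, translations by $V$ change only $v$, and translations by $U$ change only $u$. Moreover, if $x=v_0u_0.b$, then $vu.b=(vv_0^{-1})(v_0uu_0^{-1}v_0^{-1}).x$.

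Cut each of $B_V$ and $B_U$ into two sets, again with null boundaries. This cuts every plaque into four rectangles. For a finite measure $\theta$ giving them masses $\theta_{ij}$, put
$$\Delta(\theta)=\frac{|\theta_{11}\theta_{22}-\theta_{12}\theta_{21}|}{\theta_{11}+\theta_{12}+\theta_{21}+\theta_{22}},\qquad \Delta(0)=0.$$
This function is homogeneous of degree one, is $1$-Lipschitz for the $\ell^1$ norm, and vanishes on product measures. Let $\Delta(D)$ be the integral over $D$ of its value on the conditional measures of the plaques. Cuts with null boundaries generate the Borel sets, so we must show that $\Delta(D)=0$.

Let $\cQ$ be the partition into all the rectangles and the complement of $D$. If $B^W_\epsilon$ is the $\epsilon$-ball in $W$, then
\begin{equation}\label{Boundary}
\mu\{x:B_\epsilon^W.x\not\subset\cQ(x)\}\to0\quad\text{as }\epsilon\to0.
\end{equation}
The action transports plaques and rectangles, and $\Delta(\alpha^{-\bfn}D)=\Delta(D)$.

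{\it Step 2: Scales.} Take a finite partition of $X$ into small sets with null boundaries, each inside a box, and refine it by the plaques. We get a $W$-subordinate partition $\xi$ and bounded coordinates $x=vu.b$, with $b$ constant on each atom. From now on $v,u$ denote these coordinates. The identity
\begin{equation}\label{Coord}
v'u'\cdot vu=(v'v)\big((v^{-1}u'v)u\big)
\end{equation}
shows that the plaques of $\alpha^{-\bfn}D$ in $W.b$, and their rectangles, are product sets in these coordinates as well.

Fix $\bfq$ with $\chi(\bfq)>0$. For large $N$ and $1\leq k\leq N+1$, choose integer vectors
$$\bfm_k=kN\bfp+O(1),\qquad\bfn_k=(k+\tfrac12)N\bfp+A(\log N)\bfq+O(1).$$
For suitable constants $A,A',c>0$, and uniformly in $k$, we have
$$\|\alpha^{-\bfn_k}|_\gov\|\leq N^{-1},\qquad\|\alpha^{\bfn_k}|_\gov\|\leq N^{A'},\qquad\|\alpha^{\bfm_k}|_\gov\|\leq N^{A'}.$$
Also, for $l\leq k\leq N$, the maps $\alpha^{-\bfn_k}$, $\alpha^{\bfm_l-\bfn_k}$ and $\alpha^{\bfn_k-\bfm_{k+1}}$ have norm at most $e^{-cN}$ on $\gou$.

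Give $U$ a right-invariant Riemannian metric and fix a small $\rho>0$. Let centers arrive in $U$ according to a Poisson process with Haar intensity, and assign each point to the first center within distance $\rho$. The resulting partition $\cD$ cuts a given ball of radius $\epsilon$ with probability at most $1-\operatorname{vol}B_{\rho-\epsilon}/\operatorname{vol}B_{\rho+\epsilon}=O(\epsilon)$. By Fubini's theorem we can fix $\cD$, depending on $N$, so that for $x$ outside a set of measure $o(1)$, none of the balls of radius $e^{-cN/2}$ around the points $\alpha^{\bfm_l}u$, $l\leq N$, is cut.

Let $\cC_k$ be generated by $\xi$ and the $\cD$-cells of $\alpha^{\bfm_l}u$ for $l\leq k$. Let $\bar v$ be a function of $v$ with $N^{O(1)}$ values, such that $\bar vv^{-1}$ is within $N^{-A'-1}$ of $e$. The chain rule for mutual information gives
$$\sum_{k=1}^NI(\bar v;\cC_{k+1}|\cC_k)\leq H(\bar v)=O(\log N).$$
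Fix $k$ for which the summand is $O(N^{-1}\log N)$. Choose a point in every cell of $\cD$, and define $\bar u$ by requiring that $\alpha^{\bfm_{k+1}}\bar u$ be the chosen point in the cell of $\alpha^{\bfm_{k+1}}u$. Then $\bar u$ is $\cC_{k+1}$-measurable. By Pinsker's inequality, the law $\bar\theta$ of $(\bar v,\bar u)$ given $\cC_k$ is, on average, within $o(1)$ of a product measure in total variation.

{\it Step 3: Comparison.} Let $\theta$ be the law of $(v,u)$ given $\cC_k$, and let $D'=\alpha^{-\bfn_k}D$. The plaque of $D'$ through $x\in D'$ consists of points $v'u'.x$ with $\alpha^{\bfn_k}v'$ and $\alpha^{\bfn_k}u'$ bounded. So $v'u'\to e$ uniformly as $N\to\infty$, and $\alpha^{\bfm_l}(v^{-1}u'v)$ is within $e^{-cN/2}$ of $e$ for $l\leq k$. By \eqref{Coord}, the plaque lies in the $\cC_k$-atom of $x$, except for $x$ in a set of measure $o(1)$. Hence
$$\Delta(D')\leq\int\sum_{\mathfrak p}\Delta(\theta|_{\mathfrak p})\,d\mu+o(1),$$
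where $\mathfrak p$ runs over the plaques of $D'$ in $W.b$.

Next, $\bar v\bar u.b=w.x$ with $w=(\bar vv^{-1})\cdot v(\bar uu^{-1})v^{-1}$, and our estimates give $\alpha^{\bfn_k}w\to e$ uniformly. By \eqref{Boundary}, the points $x$ and $w.x$ lie in the same element of $\alpha^{-\bfn_k}\cQ$ with probability $1-o(1)$. We may therefore replace $\theta$ by $\bar\theta$ at a cost $o(1)$. The plaques are disjoint, so we may then replace $\bar\theta$ by a product measure at a cost $o(1)$. Now every summand vanishes. Thus $\Delta(D)=\Delta(D')=o(1)$, and $\Delta(D)=0$.
\end{proof}

\begin{corollary}\label{Additive}
For every $\bfn$ and every invariant $\cA$, the measure $\mu_x^{G^u_\bfn|\cA}$ is a.e. the product, in a suitable order, of the $\mu_x^{V^{[\chi]}|\cA}$ with $\chi(\bfn)>0$. Moreover,
$$h(\bfn|\cA)=\sum_{[\chi]:\,\chi(\bfn)>0}h(\bfn,V^{[\chi]}|\cA).$$
\end{corollary}

\begin{proof}
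Consider the cone on which all these exponents are positive, and take $\bfp$ in the relative interior of a facet. Exactly one class vanishes at $\bfp$. The other classes form a normal subgroup $U$ of $G_\bfn^u$. Apply Proposition \ref{Product} and repeat with $U$. The entropy formula follows from (L2).
\end{proof}

\section{The entropy of a layer}\label{SecLayers}

Let $\cB_j$ be the $\sigma$-algebra of the factor $X_j$. The Haar entropy of $\alpha^\bfn$ on $Z_j$ is $h_j(\bfn)=\frac12\sum|\chi(\bfn)|$, where the sum runs over the exponents of $Z_j$ with multiplicity. The following is a bundle version of the entropy identity of Einsiedler and Lindenstrauss; compare \cite[\S4]{W18}. We derive it directly from Theorem \ref{EL}.

\begin{lemma}\label{Shape}
For each invariant $\cA\supset\cB_{j-1}$ there is $\kappa\geq0$ such that $h(\bfn,\cB_j|\cA)=\kappa h_j(\bfn)$ for all $\bfn$. If the projections of the $\mu_x^\cA$ to $X_j$ are $Z_j$-invariant, one can take $\kappa=1$.
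\end{lemma}

\begin{proof}
Choose $x,x'$ conditionally independently over $\cA$, and let $\cA'$ be generated by $x'$. The images of $x$ and $x'$ in $X_j$ differ by an element $z\in Z_j$, which is an equivariant function of the pair. Given $\cA'$, the point $x$ has law $\mu_{x'}^\cA$, and its image in $X_j$ carries the same information as $z$. Thus
$$h(\bfn,\cB_j|\cA)=h(\bfn,z|\cA').$$
In the $Z_j$-invariant case, $z$ is uniform and independent of $\cA'$, so $\kappa=1$. In general, the right side is homogeneous in $\bfn$ and depends on $\bfn$ only through the induced automorphism of $Z_j$. This settles layers of rank at most one.

Suppose the rank is at least $2$. Let $z_0,z_1,\dots$ be conditionally independent copies of $z$ over $\cA'$. The law of $(z_1,\dots,z_k)$ is invariant under the diagonal action on $Z_j^k$, which has no virtually cyclic factor. Every subtorus invariant under a finite index subgroup is equivariantly isogenous to a power of $Z_j$. Applying Theorem \ref{EL} to the ergodic components and integrating, we find that this law has entropy $c_kh_j(\bfn)$, with $c_k$ independent of $\bfn$. Therefore
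$$h(\bfn,z_0|z_1,\dots,z_k)=(c_{k+1}-c_k)h_j(\bfn).$$

The left side converges to $h(\bfn,z_0|z_1,z_2,\dots)$. For a fixed finite partition of $Z_j$, this follows by interchanging two infima. The error caused by using that partition is bounded, under any conditioning, by the error without conditioning, and the latter can be made arbitrarily small.

By the law of large numbers, $z_0$ has the same conditional law given $z_1,z_2,\dots$ as given $\cA'$. So the limit is $h(\bfn,z|\cA')$, which proves the lemma.
\end{proof}

\section{The Haar family}\label{SecHaar}

\subsection{Construction}\label{SecConstruct}

Let $\ell$ be a line in $(\bR^r)^*$ spanned by a Lyapunov exponent. Let $\Pi_\ell$ be the invariant $\sigma$-algebra of sets that are constant along $V^{[\chi']}$ for every exponent $\chi'\notin\ell$. Put $\Pi=\bigvee_\ell\Pi_\ell$.

\begin{lemma}\label{HaarLeaf}
For $0\neq\chi\in\ell$ and $V=V^{[\chi]}$, the measures $\mu_x^{V|\Pi_\ell}$ and $\mu_x^{V|\Pi}$ are a.e. equal to the Haar measure of a connected subgroup $I_x^\chi\subset V$. This subgroup is equivariant and $\Pi_\ell$-measurable.
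\end{lemma}

\begin{proof}
The two measures agree by \eqref{Same}; call them $\nu_x$. Given $\chi'\notin\ell$, choose $\bfp\in\ker\chi$ with $\chi'(\bfp)>0$. Let $U\supset V^{[\chi']}$ be the subgroup formed by all exponents positive at $\bfp$. Since $\Pi_\ell$ is constant along $V^{[\chi']}$, Proposition \ref{Product}(2) shows that $\nu_x$ is constant along $V^{[\chi']}$. Hence $\nu_x$ is $\Pi_\ell$-measurable.

By (L1), $\nu_x$ is then carried by the closed subgroup $I_x^\chi$ of those elements whose right translations multiply $\nu_x$ by a scalar. So $\nu_x$ is Haar measure on $I_x^\chi$, multiplied by a positive character.

If $I_x^\chi$ is disconnected, the distance from $e$ to its other components is positive and finite. This distance tends to zero along the orbit of $x$ under an element contracting $V$, which contradicts recurrence. So $I_x^\chi$ is connected. The same argument, applied to the norm of the differential of the character and an element expanding $V$, shows that the character is trivial.
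\end{proof}

By (L3), $\mu_x^\Pi$ is invariant under the group generated by all the $I_x^\chi$. {\bf Let $L$ be the Haar family obtained from this group by Lemma \ref{Closure}.}

\subsection{Entropy comparison}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\ell=\bR\chi$. Conditioning on $\Pi_\ell$ does not change the leafwise measures for exponents outside $\ell$. By Corollary \ref{Additive} and (L2),
$$h(\bfn,\Pi_\ell)=h(\bfn)-h(\bfn|\Pi_\ell)\leq C|\chi(\bfn)|\quad\text{for all }\bfn.$$
For any invariant $\cA\supset\cB_{j-1}$, it follows that
$$0\leq h(\bfn,\cB_j|\cA)-h(\bfn,\cB_j|\cA\vee\Pi_\ell)\leq C|\chi(\bfn)|.$$
By Lemma \ref{Shape}, the difference is a constant multiple of $h_j(\bfn)$. If $Z_j$ has rank at least $2$, it has an exponent outside $\ell$, so this multiple is zero. Adding the $\Pi_\ell$ one at a time, we obtain for such layers
\begin{equation}\label{NoLoss}
h(\bfn,\cB_j|\cB_{j-1})=h(\bfn,\cB_j|\cB_{j-1}\vee\Pi).
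\end{equation}

Let $\mathcal J$ index the layers covered by $L$. By Lemma \ref{Family}(3), the exponents of $L_x$ are those of these layers. By Lemmas \ref{HaarLeaf} and \ref{Recurrence}, if $\chi(\bfn)>0$ then $h(\bfn,V^{[\chi]}|\Pi)$ is the sum of the exponents of $I_x^\chi\subset L_x$ at $\bfn$. Thus Corollary \ref{Additive} gives
$$\sum_{j=1}^Jh(\bfn,\cB_j|\cB_{j-1}\vee\Pi)=h(\bfn|\Pi)\leq\sum_{j\in\mathcal J}h_j(\bfn).$$
For $j\in\mathcal J$, Lemma \ref{Closure} shows that $\mu_x^\Pi$ projects to a $Z_j$-invariant measure on $X_j$. The $j$-th term on the left is then $h_j(\bfn)$. Hence all terms with $j\notin\mathcal J$ vanish. Together with \eqref{NoLoss}, this proves the dichotomy.

The entropy of $\mu$ relative to the base of $L$ is $\sum_{j\in\mathcal J}h_j(\bfn)$. Indeed, on the images of an orbit $L_x.x$, the map $X_j\to X_{j-1}$ has Haar fibers if $j\in\mathcal J$, and finite fibers otherwise. So the base has entropy $\sum_{j\notin\mathcal J}h(\bfn,\cB_j|\cB_{j-1})$. By the dichotomy and Lemma \ref{Shape}, only layers of rank one contribute, and each contributes a multiple of $|\chi(\bfn)|$ for one of its exponents $\chi$. For general $\Sigma$, average over the ergodic components and use homogeneity in $\bfn$.
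\end{proof}

\subsection{Consequences}\label{SecCons}

We first recover Theorem \ref{Wang}. In the absence of virtually cyclic factors, all layers of the torus $X_{\rm ab}=G/[G,G]\Gamma$ have rank at least $2$, since each is isogenous to a factor of it. For a suitable $\Sigma$, the group $H=L_x[G,G]$ is constant on each $\Sigma$-ergodic component. If $H=G$, then $L_x=G$ and $\mu=\rmm_X$. Otherwise, Theorem \ref{Main} for a tower passing through $H$ shows that $G/H\Gamma$ has zero entropy.

\begin{proof}[Proof of Corollary \ref{Maps}]
Lift $\rmm_X$ to the graph of the map. This measure on $X\times X'$ is ergodic under every finite index subgroup, because $\rmm_X$ is \cite[\S2.1]{W18}. Apply Theorem \ref{Main} with a tower that begins with the layers of $X_{\rm ab}$. They have rank at least $2$ and positive entropy, so $L$ covers them. Thus $L_x$ projects onto $G$.

For a typical $x$, the measure $\rmm_{L_x.x}$ is carried by the graph and projects to $\rmm_X$. Its conditional measures over $X$ are both Dirac measures and uniform on the fibers of $L_x.x\to X$. So this projection is bijective, and $L_x.x$ is the graph of an affine map.
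\end{proof}

\section{Rationality of leafwise measures}\label{SecRat}

In this section no layer has rank zero. Fix a regular $\bfn$, an invariant $\cA$, and rational families $M\supset M'\supset[M,M]$ such that $\mu_x^{G_\bfn^u|\cA}$ is supported in $M_x$. Write $a=\alpha^\bfn$.

The quotient $F_x=M_x/M'_x$ is a vector space, and the image $\Lambda_x$ of $M_x\cap\Gamma_x$ is a lattice in it. By Lemma \ref{Recurrence}, $F_x=F_x^u\oplus F_x^{cs}$, according to whether the exponents at $\bfn$ are positive or not. We use quotient norms from $\gog$, with the Lyapunov subspaces orthogonal. There are $\theta_0,\theta_1>0$ such that, uniformly in $x$ and $k\geq1$,
$$\|a^{\pm k}|_{F_x}\|\ll e^{\theta_1k},\qquad\|a^{-k}|_{F_x^u}\|\ll e^{-\theta_0k},\qquad\|a^k|_{F_x^{cs}}\|\ll k^{\dim G}.$$
Let $P_x\subset F_x^u$ be the span of the image of $\supp\mu_x^{G^u_\bfn|\cA}$, and put $Q_x=P_x\oplus F_x^{cs}$.

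\begin{proposition}\label{Rational}
If, for a.e. $x$, the space $P_x$ lies in no proper $\Lambda_x$-rational subspace of $F_x$, then $P_x=F_x^u$ a.e.
\end{proposition}

The position of $\Lambda_x$ relative to the Lyapunov subspaces may be transcendental, so arithmetic is available only one layer at a time. Filter $F_x$ by the images of the groups $M_x\cap G_j$. By Lemma \ref{Family}(3), the non-zero successive quotients are the Lie algebras of the layers covered by $M$ but not by $M'$, with their standard rational structures. Let $Z$ be the last non-zero term of the filtration. From now on, implied constants may depend on $x$.

\subsection{Lattice vectors near $Q_x$}

\begin{lemma}\label{Liouville}
There is $D$ such that, for a.e. $x$:
\begin{enumerate}
\item $\|\omega|_{F_x^u}\|\gg\|\omega\|^{-D}$ for all non-zero $\omega$ in the dual lattice $\Lambda_x^*$;
\item If $Z\not\subset Q_x$, then $\dist(\gamma,Q_x)\gg|\gamma|^{-D}$ for all non-zero $\gamma\in\Lambda_x\cap Z$.
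\end{enumerate}
\end{lemma}

\begin{proof}
In a layer, the product of the eigencoordinates of a non-zero lattice vector $\gamma$ is a field norm, so it is bounded away from zero. Each coordinate therefore has size $\gg|\gamma|^{-\dim G}$. The same holds for the dual lattice. For (1), restrict $\omega$ to the last term of the filtration on which it is non-zero. This gives a dual lattice vector of a layer, and every layer has an unstable direction.

For (2), Lemma \ref{Recurrence} gives $Q_x\cap Z=kS$, where $S$ is a fixed proper graded subspace and $k$ is Haar distributed in $K$. Choose a non-zero functional $\eta$ that vanishes on $S$ and on all Lyapunov subspaces but one. It suffices to bound $|\eta(k^{-1}\gamma)|$ from below.

The characters of $K$ on the remaining Lyapunov subspace are distinct on the identity component $K^\circ$, by total irreducibility. So on each coset of the torus $K^\circ$, the function $k\mapsto\eta(k^{-1}\gamma)$ is a trigonometric polynomial with fixed frequencies and a coefficient of size $\gg|\gamma|^{-\dim G}$. Such a polynomial is smaller than $\epsilon$ times its largest coefficient only on a set of measure $O(\epsilon^c)$, where $c>0$ depends on the frequencies \cite{FM06}. Take $\epsilon$ to be a large negative power of $|\gamma|$ and apply the Borel--Cantelli lemma.
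\end{proof}

In the other direction, entropy produces lattice vectors extremely close to $Q_x$. Put $A=2\theta_1+1$, and write $\gamma^u$ for the $F_x^u$-component of $\gamma$.

\begin{lemma}\label{Abundance}
For every $C$, a.e. $x$, and all $N\geq N_0(x,C)$, the following holds. For each functional $\eta$ of norm one on $P_x$, there are $\gamma\in\Lambda_x$ and $p\in P_x$ with
$$|\gamma|\leq e^{AN},\qquad|\gamma^u-p|\leq e^{-CN},\qquad|\eta(p)|\geq e^{-AN}.$$
\end{lemma}

\begin{proof}
We may assume $P_x\neq0$. Take $\cP$ and $\xi$ from (L4), and put $h=h(\bfn|\cA)$. After a null set is discarded, two points $x$ and $u.x$ of an atom of $\xi$ have a relative position in $P_x$, namely the image of $u$. So the atom maps to an affine space over $P_x$. A {\it $\tau$-slab} is the preimage of the $\tau$-neighborhood of an affine hyperplane.

The image of $\mu_x^\xi$ spans this affine space. Indeed, the dimension of its span cannot increase from $x$ to $ax$, so it is $a$-invariant a.e., and the atoms of $a^k\xi$ exhaust the leaves. Let $\Theta_\delta$ be the union of the atoms in which every $\delta$-slab has conditional measure at most $1-\delta$. By compactness, $\mu(\Theta_\delta)\to1$ as $\delta\to0$.

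Fix $\delta$, and choose $R$ so that positions in an atom of $\xi_R$ differ by less than $\delta/2$. Choose an integer $C'\geq3$ with $\theta_0C'>C$, and put
$$c=-\frac{\log(1-\delta)}{3R},\qquad\epsilon=\frac c{4C'}.$$
Let $\Omega_N$ be the set of points $y$ such that:
\begin{enumerate}
\item[(a)] $a^{iR}y\in\Theta_\delta$ for at least half of the integers $0\leq i<\lfloor N/R\rfloor$;
\item[(b)] $e^{-(h+\epsilon)k}\leq\mu_y^\xi(\xi_k(y))\leq e^{-(h-\epsilon)k}$ for all $k\geq N$;
\item[(c)] $\mu_y^\cA(\cP_{(t,C'N]}(y))\geq e^{-(h+\epsilon)(C'N-t)}$ for some integer $t\in[N,2N]$.
\end{enumerate}
Outside a set of measure at most $2(1-\mu(\Theta_\delta))$, every point lies in $\Omega_N$ for all large $N$. For (a) and (b), use the ergodic theorem and (L4). For (c), note that almost all $a$-ergodic components have relative entropy $h$. The conditional Shannon--McMillan--Breiman theorem gives sets of measure close to one on which $\mu^\cA_z(\cP_{(0,k]}(z))\geq e^{-(h+\epsilon)k}$ for all $k$ beyond a fixed bound. Almost every orbit visits one such set with positive frequency, hence during $[N,2N]$ for all large $N$.

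Work in one atom of $\xi$. Given an $e^{-AN}$-slab, let $S_k$ be the union of the $\xi_k$-atoms that meet it. If $N$ is large and $k\leq N$, then $a^k$ maps $S_{k+R}\cap\xi_k(y)$ into a $\delta$-slab. When $a^ky\in\Theta_\delta$, this set thus has conditional measure at most $1-\delta$ in $\xi_k(y)$. Therefore
$$\mathbf 1_{S_{jR}}(y)\,(1-\delta)^{-\#\{0\leq i<j\,:\,a^{iR}y\in\Theta_\delta\}},\qquad j\leq N/R,$$
is a supermartingale for the filtration $(\xi_{jR})$. By (a), the $\xi_N$-atoms that contain a point of $\Omega_N$ in the slab have total measure at most $e^{-cN}$.

Sort the points of $\Omega_N$ in our atom into classes, according to the least $t$ in (c) and the atom of $\cP_{(t,C'N]}$. By (c), there are at most $e^{(h+\epsilon)(C'N-t)}$ classes with a given $t$. Call a class {\it flat} if it lies in an $e^{-AN}$-slab, up to a null set. By (b) and the last paragraph, a flat class is covered by at most $e^{-cN+(h+\epsilon)t}$ atoms of $\xi_t$. Within each of these it lies in one atom of $\xi_{C'N}$, of measure at most $e^{-(h-\epsilon)C'N}$. So the flat classes have total measure at most
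$$(N+1)e^{-cN+2\epsilon C'N}=(N+1)e^{-cN/2}.$$
Apply the Borel--Cantelli lemma, and let $\delta\to0$. We conclude the following for a.e. $x$, all large $N$ and every $\eta$. There is $y=u.x\in\xi(x)$, with the same $\cP$-name as $x$ during $(2N,C'N]$, whose relative position $p$ satisfies $|\eta(p)|\geq e^{-AN}$.

If $\cP$ is fine enough, Lemma \ref{Family}(1) gives $a^ky=w_k.a^kx$ for these times $k$, with $w_k\in M_{a^kx}$ small. Small displacements are unique, so $w_{k+1}=a(w_k)$. Hence $w=a^{-k}w_k$ does not depend on $k$, and $w^{-1}u\in M_x\cap\Gamma_x$. Its image in $\Lambda_x$ is $\gamma=p-\bar w$, where $\bar w$ is the image of $w$. Taking $k=2N+1$ gives $|\bar w|\ll e^{2\theta_1N}$. Taking $k=C'N$ gives $|\bar w^u|\ll e^{-\theta_0C'N}$. The lemma follows.
\end{proof}

\begin{lemma}\label{Span}
Suppose that $Q_x+Z=F_x$ a.e. There is $B$ such that, for every $C$, a.e. $x$ and all large $N$, the vectors $\gamma\in\Lambda_x$ with $|\gamma|\leq e^{BN}$ and $\dist(\gamma,Q_x)\leq e^{-CN}$ span $F_x/Z$.
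\end{lemma}

\begin{proof}
Let $\omega\in\Lambda_x^*$ be non-zero, vanish on $Z$, and have norm at most $e^N$. We first find a vector of the required kind on which $\omega$ does not vanish.

Fix $B_1$ with $\theta_0B_1>D+2A+2$, and let $C_1>A$ be large. There are sets of measure close to one on which $N_0(z,C_1)$ is bounded and the surjection $P_z\to F_z^u/Z^u$ has a bounded right inverse. For a.e. $x$ and all large $N$, some point $z=a^{-k}x$ with $B_1N\leq k\leq2B_1N$ lies in a fixed one of these sets.

Put $\omega'=\omega\circ a^k$, a functional on $F_z$. Since it vanishes on $Z$, Lemma \ref{Liouville}(1) gives
$$\|\omega'|_{P_z}\|\gg\|\omega'|_{F_z^u}\|\gg e^{\theta_0k-DN},\qquad\|\omega'|_{F_z^{cs}}\|\ll k^{\dim G}e^N.$$
Apply Lemma \ref{Abundance} at $z$, with the constant $C_1$, to the normalization of $\omega'|_{P_z}$. We get $\gamma'\in\Lambda_z$ whose unstable component contributes $\gg e^{\theta_0k-(D+A)N}$ to $|\omega'(\gamma')|$. Its other component contributes $\ll k^{\dim G}e^{(A+1)N}$. By the choice of $B_1$, we have $\omega'(\gamma')\neq0$. So $\gamma=a^k\gamma'$ satisfies
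$$\omega(\gamma)\neq0,\qquad|\gamma|\ll e^{(2\theta_1B_1+A)N},\qquad\dist(\gamma,Q_x)\ll e^{(2\theta_1B_1-C_1)N}.$$
The exponent in the bound for $|\gamma|$ does not depend on $C_1$.

Now choose vectors one at a time. If those chosen so far have norm at most $e^{N'}$, with $N'\geq N$, and do not span $F_x/Z$, then some non-zero $\omega\in\Lambda_x^*$ of norm $e^{O(N')}$ vanishes on them and on $Z$. Apply the above with $N$ replaced by a fixed multiple of $N'$. The process ends after at most $\dim G$ steps.
\end{proof}

\subsection{From approximate to exact relations}

\begin{proof}[Proof of Proposition \ref{Rational}]
We use induction on $\dim F_x$. The inductive hypothesis for $F_x/Z$ gives $Q_x+Z=F_x$. Suppose that $P_x\neq F_x^u$; by ergodicity this holds a.e. Then $Z\not\subset Q_x$, so Lemma \ref{Liouville}(2) applies.

Choose a basis of $F_x/Z$ from the vectors in Lemma \ref{Span}. It defines a rational linear section $\sigma_N:F_x/Z\to F_x$. By Cramer's rule there is $B'$, independent of $C$, such that $\sigma_N$ has norm and denominator at most $e^{B'N}$, and
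$$\dist(\sigma_Nf,Q_x)\leq e^{(B'-C)N}|f|.$$
Evaluate $\sigma_N-\sigma_{N+1}$ on a fixed basis of the lattice in $F_x/Z$, and clear denominators. We get vectors of $\Lambda_x\cap Z$ of norm $\ll e^{3B'N}$, at distance $\ll e^{(3B'-C)N}$ from $Q_x$. If $C>3B'(D+1)$, Lemma \ref{Liouville}(2) forces them to vanish for all large $N$. So $\sigma_N$ is eventually constant. Its image $E_x$ is a rational complement of $Z$ contained in $Q_x$.

Since $Q_x\cap Z$ contains no non-zero rational vector, $E_x$ is the span of $\Lambda_x\cap Q_x$. It is therefore measurable and equivariant, hence graded. Thus $E_x^u\subset P_x$. As $E_x$ is a proper rational subspace, our hypothesis gives $E_x^u\neq P_x$.

Apply Lemma \ref{Abundance} with $C>A(D+1)$ and with $\eta$ vanishing on $E_x^u$. The resulting $\gamma$ is not in $E_x$. Its component in $Z$ along $E_x$ is non-zero, has bounded denominator and norm $\ll e^{AN}$, and lies within $e^{-CN}$ of $Q_x$. For large $N$ this contradicts Lemma \ref{Liouville}(2).
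\end{proof}

\section{The rank one fibers}\label{SecRankOne}

\subsection{Case of no rank zero layers}

\begin{proof}[Proof of Theorem \ref{Three}]
Let $L$ be any Haar family containing the one from \S\ref{SecConstruct}. For $\chi\neq0$, let $M_x^\chi$ be the smallest subgroup rational at $x$ that contains $L_x$ and $\supp\mu_x^{V^{[\chi]}}$. This is a rational family. By Lemma \ref{Family}(2), the supports of leafwise measures normalize every rational family. Normalizers are rational, so the groups $M_x^\chi$ normalize $L_x$ and one another.

We claim that the exponents of $M^\chi_x/L_x$ lie on the line $\ell=\bR\chi$. Take $\cA=\bigvee_{\ell'\neq\ell}\Pi_{\ell'}$. By \eqref{Same} and Lemma \ref{HaarLeaf}, conditioning on $\cA$ does not change the leafwise measure along $V^{[\chi]}$. For $\chi'\notin\ell$, it turns the leafwise measure along $V^{[\chi']}$ into Haar measure on $I_x^{\chi'}\subset L_x$.

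Let $\bfn$ be regular with $\chi(\bfn)>0$. By Corollary \ref{Additive}, we are in the setting of Section \ref{SecRat}, with
$$F_x=M_x^\chi/L_x[M_x^\chi,M_x^\chi].$$
Here $P_x$ is spanned by the image of $\supp\mu_x^{V^{[\chi]}}$. It lies in no proper rational subspace, by minimality of $M_x^\chi$. Proposition \ref{Rational} gives
\begin{equation}\label{Full}
F_x^u=P_x.
\end{equation}
So every exponent of $F_x$ that is positive at $\bfn$ lies on $\ell$. For any $\chi'\notin\ell$ we can choose $\bfn$ with $\chi'(\bfn)>0$ as well. Hence all exponents of $F_x$ lie on $\ell$. The exponents of $M_x^\chi/L_x$ are sums of these, which proves the claim.

We use the following observation twice. If two rational families are nested and all exponents of their quotient vanish, then they are equal. This follows from Lemma \ref{Family}(3), since no layer has rank zero.

Fix a regular $\bfn$, and let $M_x$ be the product of the $M_x^\chi$ over the classes $[\chi]$ with $\chi(\bfn)>0$. These classes span distinct lines. The intersection of one factor with the product of the others has only zero exponents modulo $L_x$, so it equals $L_x$. This proves (1) and (2).

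By Corollary \ref{Additive}, $\mu_x^{G_\bfn^u}$ is supported in $M_x$. So the base of $M$ is contained in every $G_\bfn^u$-subordinate $\sigma$-algebra, and conditioning on it does not change $\mu_x^{G^u_\bfn}$. By (L2), the base has zero entropy for $\alpha^\bfn$, hence also for $\alpha^{-\bfn}$.

By the Rokhlin--Sinai theorem, a zero entropy factor is measurable with respect to every increasing generating partition. Apply this to the partition in (L4) for $-\bfn$. Then $v.x\in M_x.x$ for $\mu_x^{G^u_{-\bfn}}$-a.e. $v$, and Lemma \ref{Family}(2) gives $v\in M_x$. Thus $M_x$ contains $M_x^\chi$ for every $\chi\neq0$. The argument of the previous paragraph now applies to every element of $\bZ^r$, which proves (3).

For later use, note that the exponents of $M_x^{-\chi}M_x^\chi/M_x^\chi$, where $\chi(\bfn)>0$, lie both on $\ell$ and on the other lines. So they vanish, and $M^{-\chi}\subset M^\chi$. By symmetry,
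\begin{equation}\label{Symmetric}
M^{-\chi}=M^\chi.\qedhere
\end{equation}
\end{proof}

\subsection{Case of Anosov actions}

\begin{proof}[Proof of Theorem \ref{Anosov}]
There is no zero exponent, and hence no layer of rank zero.

We first show that every rational family takes finitely many values. By Lemmas \ref{Recurrence} and \ref{Family}(1), its values are graded and lie in finitely many conjugacy classes. Suppose that $H$ and $gHg^{-1}$ are both graded, and let $N$ be the normalizer of $H$. The coset $gN$ is fixed by the hyperbolic Jordan parts of the action. If $g\in G_{j-1}N$, its image in the vector space $G_{j-1}N/G_jN$ is a fixed vector, hence zero. By induction $g\in N$. So each conjugacy class contains at most one graded subgroup.

Let $L$ have maximal dimension among the Haar families containing the one from \S\ref{SecConstruct}, and construct $M^\chi$ and $M$ as above. Pass to a finite index subgroup and an ergodic component on which all these groups are constant. It remains to show that the action on each non-trivial $R=M^\chi/L$ is virtually cyclic. We use Ratner's polynomial divergence argument, as in \cite{R91} and \cite[\S6]{W18}.

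The layers of $R$ have rank one and exponents on $\bR\chi$. So some subgroup $\Xi\subset\bZ^r$ of rank $r-1$ acts trivially on them, and hence unipotently on $R$. Let $a=\alpha^\bfn$ with $\bfn\in\Xi$. By \eqref{Full} and \eqref{Symmetric}, the logarithms of the supports of $\mu_x^{V^{[\chi]}}$ and $\mu_x^{V^{[-\chi]}}$ generate the Lie algebra of $R$. It therefore suffices to prove that $a$ fixes these supports pointwise modulo $L$. We treat $\chi$, and write $\bar V$ for the image of $V^{[\chi]}\cap M^\chi$ in $R$.

The points at which $L$ is rational with a given height form an invariant finite union of compact $N_G(L)$-orbits. By the proof of Lemma \ref{Family}, one such set carries $\mu$. Its quotient $\bar X$ by $L$ is a compact metric space, on which $\alpha$ and $R$ act continuously. Let $\bar\mu$ be the image of $\mu$, and let $\nu_x$ be its $a$-ergodic component at $x\in\bar X$.

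The stabilizer of $\nu_x$ in $\bar V$ is closed and equivariant. It is connected by the recurrence argument in Lemma \ref{HaarLeaf}. If it were non-trivial, Lemma \ref{Closure}, applied to its preimage in $M^\chi$ and the $a$-invariant sets of $\bar X$, would give a larger Haar family. So it is trivial a.e.

Suppose $a$ does not fix the support modulo $L$. Choose two conditionally independent points in an atom of a $V^{[\chi]}$-subordinate partition with sufficiently large atoms. This gives a coupling $(x,w.x)$ of $\bar\mu$ with itself, where $w\in\bar V$ is bounded and $a(w)\neq w$ with some probability $\delta>0$. Take a compact set $\Omega$ with $\bar\mu(\Omega)>1-\delta/2$ on which $\nu_x$ is continuous and has trivial stabilizer, and on which the empirical measures of $a$ converge uniformly to $\nu_x$. Pushing the coupling forward by elements that contract $\bar V$, we find $x_i,w_i.x_i\in\Omega$ with $w_i\to e$ and $a(w_i)\neq w_i$.

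The map $t\mapsto a^t\log w_i$ is a non-constant polynomial of bounded degree. Let $T_i$ be the first positive time at which its norm is $1$; then $T_i\to\infty$. Along a subsequence, $x_i\to x\in\Omega$, and the polynomials $s\mapsto a^{sT_i}\log w_i$ converge on $[0,1]$ to a polynomial $\phi$ with $|\phi(1)|=1$.

For each $\epsilon>0$, the empirical measures of both $x_i$ and $w_i.x_i$ over the times $[(1-\epsilon)T_i,T_i]$ converge to $\nu_x$. Since $a^t(w_i.x_i)=a^t(w_i).a^tx_i$, letting $\epsilon\to0$ shows that $\exp\phi(1)$ preserves $\nu_x$. This contradicts $x\in\Omega$. Hence $\Xi$ acts trivially on $R$.
\end{proof}

\section{Example of non-rigidity}\label{SecExample}

\subsection{The action}

Let $A,B\in\operatorname{SL}(2,\bZ)$ have eigenvalues $\lambda_A,\lambda_B>1$ that generate different quadratic fields. Let $(n_1,n_2)\in\bZ^2$ act on
$$E_0\oplus\dots\oplus E_4=\bR\oplus\bR^2\oplus\bR\oplus\bR^2\oplus(\bR^2\otimes\bR^2)$$
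by $1\oplus A^{n_1}\oplus1\oplus B^{n_2}\oplus(A^{n_1}\otimes B^{n_2})$. Let $G$ be the group of block lower triangular matrices with identity diagonal blocks, and $\Gamma$ its integer points. Conjugation defines an action $\alpha$ on $X=G/\Gamma$. For $x=g\Gamma$, let $\pi_j(x)$ be the block $g_{j+1,j}\in\operatorname{Hom}(E_j,E_{j+1})$ modulo integer matrices.

The first column is an abelian normal subgroup $F\cong E_1\oplus\dots\oplus E_4$. Its summands give the last four layers of a tower. They have ranks $1,0,1,2$, and the nine exponents of $F$ are distinct. The layer in Theorem \ref{Example} will be the center $E_4$.

We use four invariant abelian subgroups, given by their Lie algebras:
\begin{gather*}
R=\operatorname{Hom}(E_0,E_1),\qquad H_1=\operatorname{Hom}(E_1,E_2),\qquad H_2=\operatorname{Hom}(E_2,E_3),\\
H_3=\{y\mapsto b\otimes y:\ b\in\bR^2\}\subset\operatorname{Hom}(E_3,E_4).
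\end{gather*}
The action on each is generated by one hyperbolic matrix. The groups $H_2$ and $H_3$ commute with $R$, while $H_1$ and $R$ generate a Heisenberg group.

\subsection{The invariant measure}

Call $R.x$ a {\it rational $R$-torus} if $x$ is a rational point. Let $\cF$ be the set of $\alpha$-invariant probability measures that are carried by finitely many rational $R$-tori and have entropy greater than $\frac12\log\lambda_A$ for $\alpha^{(1,0)}$. It contains the Haar measure on the $R$-orbit of the origin. Rational points have finite $\alpha$-orbits. So each $\nu\in\cF$ has zero entropy for $\alpha^{(0,1)}$, and projects to a finitely supported measure on $G/F\Gamma$.

\begin{lemma}\label{Perturb}
Let $\nu\in\cF$ and $j\in\{1,2,3\}$. Then $\nu$ is a limit of measures in $\cF$ whose images under $\pi_j$ have largest atoms of mass tending to zero.
\end{lemma}

\begin{proof}
Choose $m$ so that $m\bZ^2$ fixes a rational point $x$ on each of the tori carrying $\nu$. Let $N=\langle R,H_j\rangle$. For some $q$, the group $\Gamma_x$ contains the lattice of $N$ generated by the $q$-th powers of the integer points of $R$ and $H_j$. After a dilation, $N.x$ is thus finitely and equivariantly covered by $N/(N\cap\Gamma)$.

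Lift the normalized restriction of $\nu$ to $R.x$ to an $m\bZ^2$-invariant measure $\nu_0$ on the $R$-orbit of the origin in this cover. It suffices to approximate $\nu_0$ by $m\bZ^2$-invariant measures on finitely many rational $R$-tori, with loss of entropy tending to zero, whose $H_j$-coordinates are uniform on periodic orbits of growing length. One then projects to $X$, sums over the tori, and averages over $\bZ^2/m\bZ^2$. Replacing $A$ and $B$ by their $m$-th powers, we assume $m=1$.

Closing up a homoclinic orbit in the torus of $H_j$ gives, for all large $p$, an orbit $(v_t)_{t\in\bZ}$ of least period $p$ with
$$\dist(v_t,0)\ll\lambda^{-\dist(t,p\bZ)},\qquad\lambda=\min(\lambda_A,\lambda_B).$$
For $j=2,3$, take the product of $\nu_0$ with the uniform measure on this orbit.

Let $j=1$. The cover consists of the triples $(v,b,z)\in\bT^2\times\bR^2\times\bT$, with $v$ a row vector, modulo the relations $(v,b,z)\sim(v,b+k,z+vk)$ for $k\in\bZ^2$. The group $R$ translates $b$. The map $\alpha^{(0,1)}$ is trivial, and $\alpha^{(1,0)}(v,b,z)=(vA^{-1},Ab,z)$. Hence $(v_t,b_t,z_t)$ is an orbit whenever
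\begin{equation}\label{Digits}
b_{t+1}=Ab_t+k_t,\qquad z_{t+1}=z_t+v_{t+1}k_t,\qquad k_t\in\bZ^2.
\end{equation}
A bounded sequence of digits $(k_t)$ determines a unique bounded solution $(b_t)$. The solution is linear in the digits, and the coefficient of $k_i$ in $b_t$ is $O(\lambda^{-|t-i|})$. By taking $b_t\in[0,1)^2$, we represent $\nu_0$, for which $v=0$ and $z=0$, by a bounded stationary process $(k_t)$.

Let $s$ be large and $p=s^2$. Divide $\bZ$ into blocks $[isp,(i+1)sp)$, each consisting of $s$ periods. Define new digits as follows. On the first $s-1$ periods of a block, put $k'_t=0$ if $\dist(t,p\bZ)\leq s$, and $k_t'=k_t$ otherwise. On the last period, put $k'_t=-\sum_{i=1}^{s-1}k'_{t-ip}$.

Since $v_t$ has period $p$, the sum of $v_{t+1}k'_t$ over each block is exactly zero. So \eqref{Digits} with the new digits has a solution $(v_t,b'_t,z'_t)$ with $b'_t$ bounded and $z'_t=0$ at the start of every block. The $z'_t$ are rational with bounded denominators, so these orbits lie on finitely many rational $R$-tori. Averaging the law of this point over one block of times gives an invariant measure $\nu_s$.

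We have $k_t'=O(s)$ and $z_t'=O(s\lambda^{-s})$. Outside a set of times of density $O(1/s)$, both $v_t$ and $b'_t-b_t$ are $O(s\lambda^{-s})$. Thus $\nu_s$ and $\nu_0$ have a joining under which the distance between the two points tends to zero in probability. It follows that $\nu_s\to\nu_0$. Fano's inequality, applied to finite partitions with $\nu_0$-null boundaries, shows that the lower limit of the entropies of the $\nu_s$ is at least the entropy of $\nu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Example}]
The entropy of a $C^\infty$ map of a compact manifold is upper semicontinuous in the measure \cite{N89}. On the compact space $\overline\cF$, consider the following countably many non-negative upper semicontinuous functions:
\begin{itemize}
\item the entropy of $\alpha^{(0,1)}$;
\item the entropy of $\alpha^{(1,0)}$ on $G/F\Gamma$;
\item the mass of $\pi_j^{-1}(y)$, for each $j\in\{1,2,3\}$ and each rational point $y$.
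\end{itemize}
The first two vanish on $\cF$. With Lemma \ref{Perturb}, we see that each function is less than any given $\epsilon>0$ on a dense open set. By Baire's theorem, they all vanish at some measure in $\overline\cF$. This measure has entropy at least $\frac12\log\lambda_A$ for $\alpha^{(1,0)}$. Let $\mu$ be an ergodic component on which all the functions vanish and $\alpha^{(1,0)}$ has positive entropy.

No Haar family covers $E_4$, since otherwise $\alpha^{(0,1)}$ would have positive entropy.

Let $M$ be a rational family whose base has zero entropy. If $M_x\cap F$ were trivial, then $M_x.x$ and $F.x$ would determine $x$ up to finitely many choices. Then $\alpha^{(1,0)}$ would have zero entropy. So $M_x\cap F$ is a non-trivial rational family. It is graded, and the exponents of $F$ are distinct. By Lemma \ref{Family}(3), it is a sum of some of the spaces $E_j$.

Suppose it contains $E_j$ but not $E_{j+1}$, where $j\leq3$. Intersect it with $\bigoplus_{i\geq j}E_i$ and divide by $\bigoplus_{i\geq j+2}E_i$. We find that $E_j$ is a rational subspace of $E_j\oplus E_{j+1}$ for the lattice induced by $\Gamma_x$. This lattice consists of the vectors $(k,g_{j+1,j}k+l)$ with $k,l$ integral. So $\pi_j(x)$ is rational, which happens only on a null set. Therefore $M_x\supset E_4$ almost everywhere.

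Finally, if $L\subset M$ is a Haar family, then $n_1\log\lambda_A+n_2\log\lambda_B$ is an exponent of $M_x/L_x$. It vanishes at no non-zero integer vector. Under the conclusion of Theorem \ref{Three}, every exponent of $M_x/L_x$ would belong to a layer of rank at most one, and so would vanish at such a vector. Hence that conclusion fails for $\mu$.
\end{proof}

\end{document}
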